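# Equidimensional decomposition of sparse polynomial systems in almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a probabilistic algorithm that computes a witness set for every equidimensional component of the affine variety defined by an arbitrary polynomial system over a field of characteristic zero. For a fixed number of variables and equations with a common support, the number of field operations is linear in the input size and almost linear in the normalized volume that bounds the degree of the variety. This is essentially optimal. For square systems with different supports, the dependence on the corresponding mixed volume is almost linear as well. No assumption is made on multiplicities, excess components or solutions at infinity.

## 1 Introduction

Our purpose is to describe all the equidimensional components of an affine variety at a cost close to the size of the description, with this size measured by the supports of the equations.

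By the theorem of Bernstein, Kushnirenko and Khovanskii [3], the mixed volume of the supports bounds the number of isolated zeros of a square system in the torus. Herrero, Jeronimo and Sabia [8] found an analogue for affine components of all dimensions. Let $\Delta=\{0,e_1,\dots,e_n\}$. If $f_1,\dots,f_n$ are supported on $\mathcal A_1,\dots,\mathcal A_n$, the degree of $V(\mathbf f)$ is at most
$$D=MV_n(\mathcal A_1\cup\Delta,\dots,\mathcal A_n\cup\Delta).$$
They also computed finite sets containing a generic linear section of each equidimensional component. Up to factors that depend on a mixed subdivision, this takes $\widetilde O(n^4dND^2)$ operations, where $d$ is the largest degree and $N=\sum_i\#(\mathcal A_i\cup\Delta)$. In [9] they removed the superfluous points, obtaining exact *witness sets* in time polynomial in mixed volumes.

A roughly quadratic cost is also found in the Kronecker solver [7] and in the decomposition algorithm built on it [12]. These methods follow each point of a fiber along a curve, to a precision comparable with the number of points. For sufficiently generic systems, van der Hoeven and Lecerf [10] obtained a nearly quadratic bound over finite fields. Over $\mathbb Q$ their bit complexity is nearly linear in the bit size of the output, which is itself quadratic in the number of solutions. We know of no published almost linear bound on the number of field operations in characteristic zero, even for two generic equations in two unknowns.

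We prove such bounds for arbitrary systems. Throughout, $K$ is a field of characteristic zero and $\varepsilon>0$ is arbitrary.

**Theorem.** *Fix $n$. There is a probabilistic algorithm that computes geometric resolutions of witness sets of all the equidimensional components of $V(\mathbf f)\subset\overline K^n$ within the following number of operations in $K$.*

1. *For $m$ polynomials supported on a set $\mathcal A$: $\ O(m\,\#\mathcal A+D^{1+\varepsilon})$, where $D=n!\operatorname{vol}\operatorname{conv}(\mathcal A\cup\Delta)$.*
2. *For $n$ polynomials supported on $\mathcal A_1,\dots,\mathcal A_n$: $\ O(dND^{1+\varepsilon})$, with $d$, $N$ and the mixed volume $D$ as above.*

In the first case the input has $m\,\#\mathcal A$ coefficients and the output may describe $D$ points, so the bound is optimal up to $D^\varepsilon$. In the second case, $d$ can be replaced by a parameter that only measures how different the supports are (Theorem 10).

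The implied constants above depend on $n$. The next bound is uniform in $n$ and $d$.

**Theorem.** *Suppose $f_1,\dots,f_m\in K[x_1,\dots,x_n]$ have degree at most $d$ and are given by a straight-line program of length $\mathcal L$. Then the same output can be computed with $O\big((\mathcal L+m)(d+1)^{(1+\varepsilon)n}\big)$ operations, where the constant depends only on $\varepsilon$.*

The algorithm uses a deformation $\mathbf f+s\mathbf g$ in which $\mathbf g$ grows strictly faster than $\mathbf f$ at infinity. We expand the solutions at $s=\infty$ to low precision only, and never follow them to $s=0$. The growth condition lets us replace any function on the deformation curve by one with poles of small order at $s=\infty$, without changing it to a prescribed order over $s=0$. The residue theorem then recovers the limit points from the short expansions. Some limit points are not isolated, and may persist for all generic deformations [14]. A second residue computation detects all of these at once.

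Several ingredients are classical. Deformations of degenerate systems go back to [5, 6, 15], and perturbations by terms of higher degree are standard in real algebraic geometry [1]. Our residue criterion rests on the duality between Bezoutians and traces [13, 17]. Recovering points from power sums, and computing these sums by transposition, follows [16, 18].

We also need fast multivariate multipoint evaluation. Over finite fields this is due to Kedlaya and Umans [11], from whom we take the splitting of exponents into digits and the reduction of composition to evaluation. The published algebraic bounds that we know in characteristic zero have exponent greater than one (see [19]), so we prove the version we need. Our proof deforms to a grid, an idea used for triangular sets in [4].

Section 2 fixes the notation and treats multipoint evaluation. Section 3 computes the isolated zeros of a square system, given a suitable system $\mathbf g$. Section 4 constructs $\mathbf g$ and proves the two theorems.

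## 2 Preliminaries

### 2.1 Definitions and notation

Let $\mathbf f$ be a family of polynomials in $K[x]=K[x_1,\dots,x_n]$, not all zero. We write $V_k(\mathbf f)$ for the union of the $k$-dimensional irreducible components of $V(\mathbf f)\subset\overline K^n$. A *witness set* of $V_k(\mathbf f)$ is its intersection with $k$ generic affine hyperplanes $L_1=\dots=L_k=0$. It has $\deg V_k(\mathbf f)$ points, which are exactly the isolated zeros of $(\mathbf f,L_1,\dots,L_k)$.

A *geometric resolution* of a finite set $Y\subset\overline K^n$ consists of a linear form $\lambda$ that is injective on $Y$, the polynomial $q=\prod_{p\in Y}(z-\lambda(p))$, and polynomials $v_1,\dots,v_n$ of degree less than $\#Y$ with $v_j(\lambda(p))=p_j$.

### 2.2 Algorithms and complexity

We count arithmetic operations and equality tests in $K$, together with operations on exponent vectors. As in [8, 9], a probabilistic algorithm is one that is correct whenever each of its random choices avoids a proper Zariski closed set. Straight-line programs (slp's) have no divisions, but may use constants.

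We use the quasi-linear algorithms for univariate multiplication, division, evaluation, interpolation, gcd, Padé approximation and Newton's identities [20]. We also use the Baur–Strassen theorem [2]: a polynomial computed by an slp of length $\mathcal L$ has its gradient computed by an slp of length $O(\mathcal L)$.

Our estimates depend on a parameter $B$, which will be the number of zeros of $\mathbf g$. All sizes will be $B^{O(1)}$. We write $U\lesssim V$ if $U=O(VB^\varepsilon)$ for every $\varepsilon>0$.

A polynomial is *short* if it has $O(\sqrt{\log B})$ variables and its partial degrees are less than given bounds $b_i=2^{O(\sqrt{\log B})}$. Its *size* is $\prod b_i$. The total degree of a short polynomial is $\lesssim1$.

Put $\beta=2^{\lceil\sqrt{\log B}\rceil}$. By writing exponents in base $\beta$, a univariate polynomial of degree less than $k$ takes the form $\Phi(z,z^\beta,z^{\beta^2},\dots)$, with $\Phi$ short of size at most $2k$. We call this *digit splitting*.

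An *elementary algebra* is a finite product of algebras $K[z_1,\dots,z_r]/(q_1(z_1),\dots,q_r(z_r))$, with the $q_j$ monic and $r=O(1)$. Products and traces in such an algebra have quasi-linear cost. If $A$ is elementary, so is $A_h:=A[t]/(t^h)$.

### 2.3 Multipoint evaluation

**Proposition 1.** *Let $R$ be a commutative $\mathbb Q$-algebra and $m,b\ge2$. A polynomial $\Phi\in R[y_1,\dots,y_m]$ with partial degrees less than $b$ can be evaluated at any $b^m$ points of $R^m$ by an slp of length $m^{O(m)}b^{m+O(1)}$.*

*Proof.* Put $E=mb$, $p(y)=\prod_{c=1}^E(y-c)$ and $G=\{1,\dots,b\}^m$. Consider systems
$$q_j=p(y_j)-r_j(\tau,y),\qquad 1\le j\le m,$$
where $r_j\in\tau R[\tau,y]$ has degree less than $E$ in $\tau$ and total degree less than $E$ in $y$. By Hensel's lemma, each $\gamma\in G$ lifts to a unique zero $\eta_\gamma\in R[[\tau]]^m$ of $\mathbf q$.

*Step 1: arithmetic modulo $(\mathbf q,\tau^E)$.* We represent classes by polynomials with partial degrees less than $E$. A product of two representatives has total degree less than $2mE$ in $y$. Successive division by $p(y_1),\dots,p(y_m)$ writes it as $U_0+\sum_jU_jp(y_j)$, where $U_0$ has partial degrees less than $E$.

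Keep $U_0$ and repeat the process with $\sum_jU_jr_j$. The total degree does not increase, and each round gains a factor $\tau$. Hence $E$ rounds suffice, and a product costs $m^{O(m)}b^{m+O(1)}$.

*Step 2: evaluation at the $\eta_\gamma$.* Modulo $\tau$, the matrix $\partial\mathbf q/\partial y$ is diagonal with entries $p'(y_j)$, and $p'$ is invertible modulo $p$. A geometric series therefore gives
$$W=-(\partial\mathbf q/\partial y)^{-1}\,\partial_\tau\mathbf q\pmod{(\mathbf q,\tau^E)}.$$
Differentiating $\mathbf q(\tau,\eta_\gamma)=0$ shows that $\eta_\gamma'\equiv W(\tau,\eta_\gamma)\pmod{\tau^E}$.

Given $\Psi_0\in R[y]$ with partial degrees less than $E$, let $\Psi_{k+1}$ be a representative of $\partial_\tau\Psi_k+W\cdot\nabla_y\Psi_k$. By the chain rule and induction,
$$\frac{d^k}{d\tau^k}\Psi_0(\eta_\gamma)\equiv\Psi_k(\tau,\eta_\gamma)\pmod{\tau^{E-k}}.$$
So for $k<E$ the coefficient of $\tau^k$ in $\Psi_0(\eta_\gamma)$ is $\Psi_k(0,\gamma)/k!$. Evaluation on the grid $G$ is done one variable at a time. We thus obtain all the series $\Psi_0(\eta_\gamma)\bmod\tau^E$ at cost $m^{O(m)}b^{m+O(1)}$.

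*Step 3: choice of the $r_j$.* Index the given points as $\xi_\gamma$, $\gamma\in G$, and put $\xi_\gamma(\tau)=\gamma+\tau(\xi_\gamma-\gamma)$. We construct the $r_j$ so that
$$\eta_\gamma\equiv\xi_\gamma(\tau)\pmod{\tau^k}\qquad(\gamma\in G)$$
for $k=1,\dots,E$ in turn. For $k=1$, take $r_j=0$.

Suppose the congruence holds for some $k<E$. Step 2, applied to $y_1,\dots,y_m$, gives vectors $\delta_\gamma\in R^m$ with $\xi_\gamma(\tau)\equiv\eta_\gamma+\tau^k\delta_\gamma\pmod{\tau^{k+1}}$. Then
$$q_j(\tau,\xi_\gamma(\tau))\equiv\tau^kp'(\gamma_j)\delta_{\gamma,j}\pmod{\tau^{k+1}}.$$
Interpolate the values $p'(\gamma_j)\delta_{\gamma,j}$ on $G$ by a polynomial $u_j$ with partial degrees less than $b$. Its total degree is less than $E$, so we may replace $r_j$ by $r_j+\tau^ku_j$. Now $\xi_\gamma(\tau)$ is a zero of $\mathbf q$ modulo $\tau^{k+1}$, and the uniqueness in Hensel's lemma gives the congruence for $k+1$.

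Finally, Step 2 gives $\Phi(\xi_\gamma(\tau))\bmod\tau^E$. This polynomial in $\tau$ has degree less than $E$, so it is known exactly, and we set $\tau=1$. Step 2 has been used $O(mE)$ times. ∎

**Corollary 2.** *Let $R$ be a commutative $K$-algebra and $A$ an elementary algebra of dimension $T$. A short polynomial $\Phi$ of size $M$ with coefficients in $R$ can be evaluated at a point with coordinates in $A\otimes_KR$ by an slp with $\lesssim M+T$ operations in $R$.*

*Proof.* Suppose first that $A=K^T$. Split all exponents in base $b=2^{\lceil(\log B)^{1/3}\rceil}$. The new number of variables is $m=O((\log B)^{2/3})$, and
$$b^m\le M\,b^{O(\sqrt{\log B})}\lesssim M,\qquad m^{O(m)}b^{O(1)}\lesssim1.$$
Apply Proposition 1 to $\lceil T/b^m\rceil$ batches of points.

In general, lift the coordinates in each factor of $A$ to polynomials of degree less than $\deg q_j$ in $z_j$. Substitution into $\Phi$ multiplies these degree bounds by at most $\deg\Phi\lesssim1$. The results can therefore be interpolated from their values on grids with $\lesssim T$ points in total. Compute these values by the first case, interpolate, and reduce modulo the $q_j$. ∎

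**Remark 3.** A unit $a$ of an elementary algebra of dimension $B$ can be inverted with $\lesssim B$ operations. Indeed, $\operatorname{Tr}\Phi(a,a^\beta,\dots)$ is a linear form in the coefficients of $\Phi$, and its gradient consists of the traces $\operatorname{Tr}(a^j)$. Corollary 2 and the Baur–Strassen theorem give these traces for $j\le B$, and hence the characteristic polynomial of $a$. The Cayley–Hamilton theorem expresses $a^{-1}$ as a polynomial in $a$, which we evaluate by Corollary 2.

## 3 Isolated zeros of square systems

In this section $\mathbf f=(f_1,\dots,f_n)$ is an arbitrary square system.

### 3.1 The deformation curve

Fix a finite set $\Sigma\subset\mathbb Z_{\ge0}^n$ containing $\Delta$, with $\#\Sigma\lesssim1$ and entries $B^{O(1)}$. For a polynomial $\varphi$, let $\nu(\varphi)$ be the least integer $k\ge0$ such that $k\operatorname{conv}\Sigma$ contains the support of $\varphi$.

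All valuations below are real valued and trivial on $K$. For a point $x$ with coordinates in a valued field, put
$$\mu(x)=\min_{\alpha\in\Sigma}v(x^\alpha)\le0.$$
By convexity, $v(\varphi(x))\ge\nu(\varphi)\mu(x)$.

We call $\mathbf g=(g_1,\dots,g_n)$ a *start system* for $\mathbf f$, with parameters $B$, $\kappa$ and $\mathcal L$ (where $1\le\kappa\le B$ and $\mathcal L\ge1$), if the following conditions hold.

- **(S1)** The system $\mathbf g$ has exactly $B$ zeros in $\overline K^n$. They are simple and have nonzero coordinates. An isomorphism of $K[x]/(\mathbf g)$ with an elementary algebra $A$ is given by the images of the $x_j$.
- **(S2)** Whenever $\mu(x)<0$, there is an $i$ with $g_i(x)\ne0$ and $v(g_i(x))\le v(f_i(x))+\mu(x)$.
- **(S3)** The quotient map $K[x]\to A$ has a $K$-linear section $\iota$. There is an integer $\rho\lesssim\kappa$ that bounds all the numbers $\nu(f_i)$, $\nu(g_i)$ and $\nu(\iota(a))$. For $a_0,\dots,a_{h-1}\in A$ and $\xi\in A_h^n$, the sum $\sum_it^i\iota(a_i)(\xi)$ can be computed with $\lesssim Bh$ operations.
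- **(S4)** The systems $\mathbf f,\mathbf g$ and their Jacobian matrices can be evaluated at a point of $A_h^n$ with invertible coordinates using $\lesssim\mathcal LBh$ operations.

Assume that such a system is given. Put
$$\mathbf H=\mathbf f+s\mathbf g,\qquad J=\det(\partial\mathbf H/\partial x),\qquad t=1/s.$$
For a zero $(s,x)$ of $\mathbf H$ in a valued field, we have $v(f_i)=v(s)+v(g_i)$. So (S2) gives
$$\mu(x)<0\ \Longrightarrow\ v(s)+\mu(x)\ge0.\tag{1}$$

Apply this in the field of Puiseux series in $t$ over $\overline K$, where $v(s)=-1$. Every zero of $\mathbf H$ has $\mu(x)=0$. Since $\Delta\subset\Sigma$, its coordinates are integral, and since $\mathbf g+t\mathbf f=0$, it reduces to a zero of $\mathbf g$. By Hensel's lemma, $\mathbf H$ has exactly $B$ zeros in this algebraically closed field, and they are simple. Together they form one vector $x(t)\in A[[t]]^n$. By (S4) and Remark 3, Newton iteration computes $x(t)\bmod t^h$ with $\lesssim\mathcal LBh$ operations.

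It follows that $\overline K(s)[x]/(\mathbf H)$ is a product of function fields. Let $\Gamma$ be the disjoint union of their smooth projective curves. The map $s:\Gamma\to\mathbb P^1$ has degree $B$. There are $B$ points over $s=\infty$, and $t$ is a local parameter at each of them. Let $\Gamma^\circ$ be their complement and $\mathcal O$ its ring of regular functions. Let $\mathcal O_k\subset\mathcal O$ consist of the functions with poles of order at most $k$ at these $B$ points.

For $P\in\Gamma^\circ$, write $\mu_P$ for $\mu(x)$ with respect to $\operatorname{ord}_P$. Since $\operatorname{ord}_Ps\ge0$, (1) implies $\operatorname{ord}_Ps+\mu_P\ge0$. Consequently
$$s^k\varphi(x)\in\mathcal O_k\qquad\text{whenever }k\ge\nu(\varphi).\tag{2}$$

### 3.2 A residue criterion

Let $F=\{P\in\Gamma: s(P)=0,\ \mu_P=0\}$ be the set of points over $s=0$ at which $x$ is finite. The set of *limit points* $Y=x(F)$ is contained in $V(\mathbf f)$. For $p\in V(\mathbf f)$, put $F_p=\{P\in F:x(P)=p\}$ and
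$$\Lambda_p(\varphi)=\sum_{P\in F_p}\operatorname{Res}_P\frac{\varphi\,ds}{J},\qquad\varphi\in\overline K[s,x].$$

We use the following theorem of Tate ([13, Appendix]; see also [17]). *If $C=\overline K[[s,X_1,\dots,X_n]]/(H_1,\dots,H_n)$ is finite and free over $\overline K[[s]]$, there is a $\overline K[[s]]$-linear form $\sigma_0:C\to\overline K[[s]]$ with $\operatorname{Tr}(c)=\sigma_0(Jc)$ for all $c\in C$, where $J=\det(\partial H_i/\partial X_j)$.*

**Proposition 4.** *A point $p\in V(\mathbf f)$ is isolated if and only if $p\in Y$ and $\Lambda_p=0$.*

*Proof.* Let $Z$ be the set of zeros $\eta$ of $\mathbf H$ in Puiseux series in $s$ with $\eta(0)=p$. Each $P\in F_p$ accounts for $\operatorname{ord}_Ps$ conjugate elements of $Z$. Define
$$\sigma(\varphi)=\sum_{\eta\in Z}\frac{\varphi(\eta)}{J(\eta)}\in\overline K((s)),\qquad\varphi\in\overline K[[s]][x].$$
For polynomial $\varphi$ we have $\Lambda_p(\varphi)=\operatorname{Res}_{s=0}\sigma(\varphi)\,ds$. Taking $\varphi=s^kx^\alpha$ shows that $\Lambda_p=0$ if and only if $\sigma$ takes its values in $\overline K[[s]]$.

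Suppose that $p$ is isolated. Then $(\mathbf H,s)$ is a regular sequence in $\overline K[[s,x-p]]$, so $C=\overline K[[s,x-p]]/(\mathbf H)$ is finite and free of positive rank over $\overline K[[s]]$. Its geometric generic fiber is $Z$, which consists of simple points. Hence $Z\ne\emptyset$, and Tate's form $\sigma_0(c)=\operatorname{Tr}(c/J)$ agrees with $\sigma$. Thus $p\in Y$ and $\Lambda_p=0$.

Conversely, suppose that $Z\ne\emptyset$ and $\sigma$ takes its values in $\overline K[[s]]$. Write
$$\mathbf H(x)-\mathbf H(x')=\mathsf M(x,x')(x-x')$$
with a polynomial matrix $\mathsf M$, and let $\delta=\det\mathsf M$. Then $\delta(x,x)=J(x)$. By Cramer's rule, each $(x_j-x_j')\delta$ lies in the ideal generated by the $H_i(x)-H_i(x')$. In particular $\delta(\eta,\eta')=0$ for distinct $\eta,\eta'\in Z$. Therefore
$$a(x)=\sum_{\eta\in Z}\frac{\delta(x,\eta)}{J(\eta)}$$
equals $1$ on $Z$. By hypothesis $a\in\overline K[[s]][x]$, and so $a|_{s=0}(p)=1$.

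Put $\varphi_j=\prod_{\eta\in Z}(x_j-\eta_j)\in\overline K[[s]][x]$. There are $b_{ij}\in\overline K[[s]][x,x']$ such that
$$(\varphi_j(x)-\varphi_j(x'))\,\delta(x,x')=\sum_ib_{ij}(x,x')\,(H_i(x)-H_i(x')).$$
Apply $\sigma$ in the variables $x'$. Since $\varphi_j$ and the $H_i$ vanish on $Z$, we get $\varphi_ja=\sum_i\sigma(b_{ij})H_i$ in $\overline K[[s]][x]$. Setting $s=0$ gives
$$(x_j-p_j)^{\#Z}\,a|_{s=0}\in(\mathbf f),\qquad1\le j\le n.$$
So $p$ is the only zero of $\mathbf f$ in the open set $\{a|_{s=0}\ne0\}$. ∎

**Example 5.** The criterion is local, and can be seen with constant perturbations. Both $(x_1^2+s,\ x_2+s)$ and $(x_1^2+s,\ x_1x_2+s)$ have two zeros tending to the origin. In the first case $J=2x_1$, the poles of the two terms of $\sigma$ cancel, and the origin is isolated. In the second case $J=-2s$ at both zeros, so $\sigma(1)=-1/s$, and the origin lies on a line of solutions.

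### 3.3 Computing on the curve

All the functions we compute are defined over $K$. We represent them by their truncated expansions in $A((t))$.

A *modulus* is a function $\Theta\in\mathcal O_\theta$, with $\theta\lesssim\kappa$, such that $t^\theta\Theta$ is a unit of $A[[t]]$. It has $\theta B$ zeros counted with multiplicity, all in $\Gamma^\circ$.

**Lemma 6.** *Let $a\in\mathcal O_k$ be known modulo $t^h$, where $1\le k,h\lesssim\kappa$. Let $x(t)$ and $t^\theta\Theta$ be known modulo $t^{h+k}$. With $\lesssim\kappa B$ operations we can compute, modulo $t^h$, a function in $\mathcal O_{\theta+\rho}$ that is congruent to $a$ modulo $\Theta\mathcal O$.*

*Proof.* We may assume that $l=k-\theta-\rho$ is positive. The map
$$A_l\to A_l,\qquad\sum_ia_it^i\mapsto\sum_it^i\iota(a_i)(x(t))$$
is $K[t]$-linear and is the identity modulo $t$. Hence there are unique $a_i\in A$ with
$$\sum_{i<l}t^i\iota(a_i)(x(t))\equiv t^{k-\theta}a/\Theta\pmod{t^l}.$$
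To find them, solve recursively modulo $t^{\lceil l/2\rceil}$, subtract the image of the solution, divide by $t^{\lceil l/2\rceil}$, and solve for the other half. By (S3) this costs $\lesssim Bl$.

Put $q=\sum_{i<l}s^{k-\theta-i}\iota(a_i)(x)$. Since $k-\theta-i>\rho$, (2) shows that $q\in\mathcal O$. By construction, $a/\Theta-q$ has poles of order at most $k-\theta-l=\rho$ over $s=\infty$. Thus $a-q\Theta\in\mathcal O_{\theta+\rho}$. One more use of (S3) gives its expansion. ∎

**Lemma 7.** *Let $\Theta$ be a modulus and $w\in\mathcal O_k$, with $k\lesssim\kappa$. Each of the following can be computed with $\lesssim\kappa B$ operations. To obtain the functions in (a) and (c) to a prescribed precision $\lesssim\kappa$, or the numbers in (b), it suffices to know the data and $x(t)$ to a precision $\lesssim\kappa$.*

*(a) Given $\phi\in K[z]$ of degree less than $2\theta B$, a function in $\mathcal O_{\theta+\rho}$ congruent to $\phi(w)$ modulo $\Theta$.*

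*(b) Given a differential $\omega=\psi\,ds$ such that $\Theta\omega$ is regular on $\Gamma^\circ$ and $\psi$ has poles of order $\lesssim\kappa$ over $s=\infty$, the numbers*
$$c_j=\sum_{P\in\Gamma^\circ}\operatorname{Res}_P(w^j\omega),\qquad0\le j<2\theta B.$$

*(c) A function $w^\dagger\in\mathcal O_{\theta+\rho}$ such that, modulo $\Theta$ in the local ring of each zero $P$ of $\Theta$,*
$$ww^\dagger\equiv1\ \text{ if }w(P)\ne0,\qquad w^\dagger\equiv0\ \text{ if }w(P)=0.$$

*Proof.* (a) By repeated squaring, with Lemma 6 applied after each step, compute functions $w_{(l)}\in\mathcal O_{\theta+\rho}$ congruent to $w^{\beta^l}$. There are $O(\log B)$ squarings, and each loses at most $\theta+\rho$ terms of precision.

Let $\Phi$ be obtained from $\phi$ by digit splitting. Then $\Phi(w_{(0)},w_{(1)},\dots)$ is congruent to $\phi(w)$. Its pole order, and the loss of precision in computing it, are at most $(\theta+\rho)\deg\Phi\lesssim\kappa$.

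To compute it, homogenize $\Phi$ with one more variable. Evaluate the result at the power series $t^{\theta+\rho}w_{(l)}$, with $t^{\theta+\rho}$ for the new variable. This is the evaluation of a short polynomial over $K$, of size $\lesssim\kappa B$, in an algebra $A_h$ of dimension $\lesssim\kappa B$. Corollary 2 applies with $R=K$. We finish with Lemma 6.

(b) Adding an element of $\Theta\mathcal O$ to $\phi(w)$ does not change the residues of $\phi(w)\omega$ on $\Gamma^\circ$. Write $\phi=\sum\phi_jz^j$. Since $ds=-dt/t^2$, the residue theorem gives
$$\sum_j\phi_jc_j=\operatorname{Tr}_{A/K}\Big([t^1]\ \psi\,\Phi(w_{(0)},w_{(1)},\dots)\Big),$$
where $[t^1]$ denotes the coefficient of $t$. As in (a), the right side is computed from the $\phi_j$ by an slp of length $\lesssim\kappa B$. Its gradient is $(c_j)$, which the Baur–Strassen theorem provides.

(c) For $\omega=d\Theta/\Theta$, part (b) gives the power sums $\sum_P\operatorname{ord}_P(\Theta)\,w(P)^j$, where $P$ runs over the zeros of $\Theta$. From them we obtain
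$$\prod_P(z-w(P))^{\operatorname{ord}_P\Theta}=z^r\chi(z),\qquad\chi(0)\ne0.$$
Compute $\phi$ of degree less than $\theta B$ with $\phi\equiv0\pmod{z^r}$ and $z\phi\equiv1\pmod\chi$. Locally at $P$, the function $\Theta$ divides $w^r$ if $w(P)=0$, and divides $\chi(w)$ otherwise. So (a), applied to $\phi$, gives $w^\dagger$. ∎

### 3.4 The algorithm

The coordinates $x_j$ may have poles over $s=0$, so Lemma 7 does not apply to them directly. The algorithm first replaces them by regular functions that agree with them to high order on $F$. We put $x_0=1$.

---

**Algorithm** `IsolatedZeros`

INPUT: A square system $\mathbf f$ and a start system $\mathbf g$ for it.

1. Compute $x(t)$ to the precision required by the following steps.
2. Choose at random two polynomials $\ell,\ell'$ supported on $\Sigma$. Put
$$u=s\ell(x),\qquad u'=s\ell'(x),\qquad\Theta_0=s^{n\rho+1}x_1\cdots x_nJ,\qquad\Theta_1=u\Theta_0.$$
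3. Compute $e=1-u'(u')^\dagger$, using the modulus $\Theta_1$. Put $w_j=e\,s\,x_j/u$ for $0\le j\le n$.
4. Compute $\hat x_j=w_0^\dagger w_j$ for $0\le j\le n$, using the modulus $\Theta_0$.
5. Choose $\lambda_0,\dots,\lambda_n$ at random. Put
$$w=\lambda_0s+\sum_{j=1}^n\lambda_j\hat x_j,\qquad\omega_j=\hat x_j\frac{ds}s\quad(0\le j\le n),\qquad\omega_*=\hat x_0\frac{ds}J.$$
6. For $j\in\{0,\dots,n,*\}$, use Lemma 7(b) with the modulus $\Theta_0$, followed by Padé approximation, to compute the rational function
$$R_j(z)=\sum_{k\ge0}z^{-k-1}\sum_{P\in\Gamma^\circ}\operatorname{Res}_P(w^k\omega_j).$$
7. Let $q_0$ and $q_*$ be the reduced monic denominators of $R_0$ and $R_*$. Put $q=q_0/\gcd(q_0,q_*)$ and $v_j=(q_0R_j)(q_0R_0)^{-1}\bmod q$ for $1\le j\le n$.

OUTPUT: The geometric resolution $(q,v_1,\dots,v_n)$ of the isolated zeros of $\mathbf f$, for the linear form $\sum_{j\ge1}\lambda_jx_j$.

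---

We now prove that the procedure is correct and bound its cost.

*The moduli.* The polynomial $x_1\cdots x_nJ=\det(x_j\,\partial H_i/\partial x_j)$ has $\nu\le n\rho$ with respect to $x$, and $\nu(x_1\cdots x_n)\le n$. By (2), the functions $\Theta_0/s$ and $\Theta_0/J$ lie in $\mathcal O$. In particular, $\Theta_0$ vanishes at every point over $s=0$, and the differentials $\Theta_0\,ds/s$ and $\Theta_0\,ds/J$ are regular on $\Gamma^\circ$.

By (S1), $\Theta_0$ is a modulus with $\theta=n\rho+n+1$. For generic $\ell$ and $\ell'$ the following hold:

- $\ell$ does not vanish at any zero of $\mathbf g$, so that $\Theta_1$ is also a modulus;
- $\operatorname{ord}_P\ell=\mu_P$ at every point $P$ over $s=0$;
- $\operatorname{ord}_P\ell'=\mu_P$ at every zero $P$ of $\Theta_1$.

*Step 3.* Let $F'=\{P\in\Gamma^\circ:\operatorname{ord}_Ps+\mu_P>0\}$. This set contains $F$ and lies over $s=0$. Among the zeros of $\Theta_1$, the function $u'$ vanishes exactly on $F'$. Thus, locally modulo $\Theta_1$, we have $e\equiv1$ on $F'$ and $e\equiv0$ at the other zeros of $\Theta_1$. There are three cases for a point $P\in\Gamma^\circ$.

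- If $P\in F'$, then $sx_j/u=x_j/\ell$ is regular at $P$, because $\operatorname{ord}_P\ell=\mu_P\le\operatorname{ord}_Px_j$. So $w_j$ is regular and $w_j\equiv x_j/\ell\pmod{\Theta_0}$.
- If $P$ is any other zero of $\Theta_1$, then $e/u$ is divisible by $\Theta_0$ at $P$, and $sx_j$ is regular by (2). So $w_j$ is regular and $w_j\equiv0\pmod{\Theta_0}$.
- If $\Theta_1(P)\ne0$, then $u$ is a unit at $P$, and $w_j$ is regular.

Hence all the $w_j$ lie in $\mathcal O$.

*Step 4.* By the above, a zero $P$ of $\Theta_0$ has $w_0(P)\ne0$ exactly when $P\in F'$ and $\mu_P=0$, that is, when $P\in F$. Therefore, locally modulo $\Theta_0$,
$$\hat x_j\equiv x_j\ \text{ at the points of }F,\qquad\hat x_j\equiv0\ \text{ at the other zeros of }\Theta_0.\tag{3}$$

*Steps 5 to 7.* Put $\lambda=\lambda_0s+\sum_{j\ge1}\lambda_jx_j$. For $p\in Y$, put $\lambda_p=\lambda(0,p)$, $p_0=1$ and $n_p=\sum_{P\in F_p}\operatorname{ord}_Ps>0$. By (3),
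$$R_j(z)=\sum_{p\in Y}\frac{n_p\,p_j}{z-\lambda_p}\quad(0\le j\le n),\qquad R_*(z)=\sum_{p\in Y}\sum_{i\ge0}\frac{\Lambda_p\big((\lambda-\lambda_p)^i\big)}{(z-\lambda_p)^{i+1}}.$$
The terms with $i\ge\max_{P\in F_p}\operatorname{ord}_P\Theta_0$ vanish. So all denominators have degree at most $\theta B$, and the $2\theta B$ coefficients given by Lemma 7(b) determine these functions.

For generic $\lambda$, the values $\lambda_p$ are distinct, and $q_0=\prod_{p\in Y}(z-\lambda_p)$. If $\Lambda_p=0$, then $R_*$ has no pole at $\lambda_p$.

If $\Lambda_p\ne0$, then $\Lambda_p$ is nonzero on the forms of some degree $i$ in $(s,x-p)$. In characteristic zero these forms are spanned by $i$th powers of linear forms. Hence $\Lambda_p((\lambda-\lambda_p)^i)$ is a nonzero polynomial in $\lambda_0,\dots,\lambda_n$, and for generic $\lambda$ the function $R_*$ has a pole at $\lambda_p$.

By Proposition 4, the roots of $q$ correspond exactly to the isolated zeros of $\mathbf f$. Comparing the residues of $R_j$ and $R_0$ gives $v_j(\lambda_p)=p_j$.

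*Complexity.* Lemma 7 is applied $O(n)$ times, where $n<\#\Sigma\lesssim1$, and the applications are nested to depth three. So all pole orders are $\lesssim\kappa$, and an initial precision $\lesssim\kappa$ suffices. Computing $x(t)$ and $J$ costs $\lesssim\mathcal L\kappa B$. The other steps cost $\lesssim\kappa B$. We have proved:

**Theorem 8.** *Given a start system for $\mathbf f$ with parameters $B,\kappa,\mathcal L$, the probabilistic algorithm `IsolatedZeros` computes a geometric resolution of the set of isolated zeros of $\mathbf f$ in $\overline K^n$ with $\lesssim\mathcal L\kappa B$ operations.*

## 4 Equidimensional decomposition

### 4.1 Reduction to square systems

Fix $0\le k<n$ and generic affine linear forms $\mathbf L=(L_1,\dots,L_k)$. We need the isolated zeros of $(\mathbf f,\mathbf L)$. If $\mathbf f$ is square, we follow [8] and put
$$f_i^{(k)}=f_i+\sum_{j=1}^kb_{ij}L_j,\qquad1\le i\le n,$$
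with generic $b_{ij}$. Otherwise, we take for $\mathbf f^{(k)}$ a family of $n$ generic linear combinations of all the $f_i$ and $L_j$.

For a point $x\notin V(\mathbf f,\mathbf L)$, the equation $\mathbf f^{(k)}(x)=0$ either is impossible or imposes $n$ independent conditions on the coefficients. A dimension count shows that $V(\mathbf f^{(k)})$ is the union of $V(\mathbf f,\mathbf L)$ and a finite set. The witness set of $V_k(\mathbf f)$ therefore consists of the isolated zeros of $\mathbf f^{(k)}$ that lie in $V(\mathbf f,\mathbf L)$.

We compute a resolution $(q,v_1,\dots,v_n)$ of the isolated zeros of $\mathbf f^{(k)}$ by Theorem 8. We then take one more generic linear combination $f_0$ of the $f_i$ and $L_j$, and replace $q$ by
$$\gcd\big(q,\ f_0(v_1,\dots,v_n)\bmod q\big).\tag{4}$$
It remains to construct start systems. In doing so we write $\mathbf f$ for $\mathbf f^{(k)}$.

### 4.2 Systems of bounded degree

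Let the equations have degree at most $d\ge1$. In this subsection the implied constants do not depend on $n$ or $d$. Put $b=1$ if $n\ge\log(d+1)$, and $b=d$ otherwise. Define
$$\Sigma=\Delta\cup b\Delta,\qquad g_j=\prod_{c=1}^{d+b}(x_j-c),\qquad B=(d+b)^n,\qquad\kappa=d/b.$$
In the first case $d+1\le2^{\sqrt{\log B}}$, and in the second $n\le\sqrt{\log B}$. In both cases $n\lesssim1$, $\kappa\lesssim1$ and $B\lesssim(d+1)^n$.

Condition (S1) holds with $A=K^B$. For (S2), choose $j$ with $v(x_j)$ minimal, so that $v(x_j)<0$. Then
$$\mu(x)=b\,v(x_j),\qquad v(g_j(x))=(d+b)\,v(x_j),\qquad v(f_j(x))\ge d\,v(x_j).$$

For (S3), suppose first that $n<\log(d+1)$. Let $\iota$ be interpolation on the grid of zeros of $\mathbf g$. Then $\nu(\iota(a))\le2n$, and digit splitting in each variable turns $\iota(a)$ into a short polynomial of size at most $2^nB\lesssim B$.

Suppose now that $n\ge\log(d+1)$. Divide the variables into at most $\sqrt{\log B}+1$ blocks, each of length at most $\lceil\sqrt{n/\log(d+1)}\rceil$. To a block $x_{j_0},x_{j_1},\dots$ attach the linear form $y=\sum_i(d+1)^ix_{j_i}$. It is injective on the grid of that block, which has at most $2^{2\sqrt{\log B}}$ points. The zeros of $\mathbf g$ thus form a grid in the new variables $y$, and we let $\iota$ be interpolation on this grid. Then $\iota(a)$ is a short polynomial of size $B$ in these variables, and $\nu(\iota(a))\lesssim1$.

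In both cases, the cost required in (S3) follows from Corollary 2 with $R=K[t]/(t^h)$.

For (S4), evaluate $g_j$ and $g_j'$ by digit splitting and Corollary 2. If the $m$ original equations are given by an slp of length $\mathcal L$, then the square system, its Jacobian matrix and $f_0$ have slp's of length $\lesssim\mathcal L+m$. This also bounds the cost of (4) by $\lesssim(\mathcal L+m)B$. Theorem 8 now gives:

**Theorem 9.** *Let $f_1,\dots,f_m\in K[x_1,\dots,x_n]$ have degree at most $d$ and be given by an slp of length $\mathcal L$. A probabilistic algorithm computes geometric resolutions of witness sets of $V_0(\mathbf f),\dots,V_{n-1}(\mathbf f)$ with $O\big((\mathcal L+m)(d+1)^{(1+\varepsilon)n}\big)$ operations. The implied constant depends only on $\varepsilon$.*

### 4.3 Sparse systems

From now on $n$ is fixed, and implied constants may depend on it. Put
$$Q_i=\operatorname{conv}(\mathcal A_i\cup\Delta),\qquad\mathcal A_0=\bigcap_{i=1}^n(\mathcal A_i\cup\Delta),\qquad Q_0=\operatorname{conv}\mathcal A_0.$$
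Let $\kappa$ be the least integer such that $Q_i\subset\kappa Q_0$ for all $i$. Then $\kappa=1$ when the supports coincide. In general $\kappa\le d\le D$, where the last inequality holds because $d=\max_iMV_n(Q_i,\Delta,\dots,\Delta)$.

#### 4.3.1 Rounding the supports

We replace each support by a bounded number of exponents. These must remain nonnegative, since we also want the zeros on the coordinate hyperplanes.

Let $\mathcal A\subset\mathbb Z^n_{\ge0}$ contain $\Delta$. Put $Q=\operatorname{conv}\mathcal A$ and $Q^+=(Q-Q)\cap\mathbb R_{\ge0}^n$, so that $Q\subset Q^+$. We construct, with $O(\#\mathcal A)$ operations, a set $S(\mathcal A)\subset\mathbb Z_{\ge0}^n$ such that
$$\Delta\subset S(\mathcal A),\qquad\#S(\mathcal A)=O(1),\qquad Q^+\subset\operatorname{conv}S(\mathcal A)\subset n(2^n+1)\,Q^+.\tag{5}$$

Choose $\alpha_1,\dots,\alpha_n\in\mathcal A$ successively, each as far as possible from the linear span of the previous ones. If $\alpha=\sum_jc_j\alpha_j$ belongs to $\mathcal A$, projection onto the $i$th Gram–Schmidt vector gives $|c_i|\le1+\sum_{j>i}|c_j|$. Hence
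$$|c_i|\le2^{n-1}\qquad(1\le i\le n).\tag{6}$$
The parallelepiped $\Pi=\sum_j[-2^n,2^n]\alpha_j$ therefore satisfies $Q-Q\subset\Pi\subset n2^n(Q-Q)$.

Let $S(\mathcal A)$ be the union of the sets $\lfloor a\rfloor+\{0,1\}^n$, where $a$ runs over the vertices of $\Pi\cap\mathbb R^n_{\ge0}$. There are $O(1)$ such vertices, the origin is one of them, and all of them lie in $\operatorname{conv}S(\mathcal A)$. Since $[-1,1]^n\subset n(Q-Q)$, (5) follows.

#### 4.3.2 The start system

Take $\Sigma=S(\mathcal A_0)$ and $S_i=S(\mathcal A_i\cup\Delta)$. Let $W_i$ be the list of the nonzero elements of $S_i$ followed by those of $\Sigma$, with repetitions kept. Define
$$g_i=\prod_{w\in W_i}(x^w-c_{i,w}),$$
where the constants in all the factors of all the $g_i$ are distinct prime numbers.

We will use the following observation.

**(∗)** *If some of these factors all have positive valuation at a point $x$, then their exponents are linearly independent.*

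Indeed, an integer relation among the exponents would give a multiplicative relation among distinct primes in the residue field, which has characteristic zero. With the trivial valuation, (∗) applies to factors that vanish at $x$.

*Condition (S1).* By (∗), at a zero of $\mathbf g$ exactly one factor of each $g_i$ vanishes, and the exponents $\mathbf w=(w_1,\dots,w_n)$ of these factors are independent. Every variable occurs in some $x^{w_i}$, so all coordinates of the zero are nonzero. Each choice $\mathbf w$ of factors with independent exponents contributes $|\det\mathbf w|$ simple zeros. Thus
$$B=\sum_{\mathbf w}|\det\mathbf w|=MV_n(Z_1,\dots,Z_n),\qquad Z_i=\sum_{w\in W_i}[0,w].$$
By (5), $Q_i\subset Z_i\subset O(1)(Q_i-Q_i)$. Since $-Q_i$ is contained in a translate of $nQ_i$, monotonicity of the mixed volume gives
$$D\le B=O(D).$$

The Smith normal form provides a basis $\pi_1,\dots,\pi_n$ of $\mathbb Z^n$ and integers $k_j\ge1$ such that the $k_j\pi_j$ form a basis of the lattice $\sum_i\mathbb Zw_i$. With $z_j=x^{\pi_j}$, the algebra of the zeros belonging to $\mathbf w$ is
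$$A_{\mathbf w}=K[z_1,\dots,z_n]/(z_1^{k_1}-\gamma_1,\dots,z_n^{k_n}-\gamma_n),\qquad\gamma_j\in\mathbb Q^*.$$
So $A=\prod_{\mathbf w}A_{\mathbf w}$ is elementary, with $O(1)$ factors.

*Condition (S2).* Let $\mu(x)<0$. Suppose every $g_i$ had a factor of positive valuation. By (∗) we would have $v(x^{w_i})=0$ for $n$ independent exponents. Then $v(x_j)=0$ for all $j$, contradicting $\mu(x)<0$.

So some $g_i$ has no such factor. Since $0$ belongs to $S_i$ and to $\Sigma$, and $Q_i\subset\operatorname{conv}S_i$, we get
$$v(g_i(x))=\sum_{w\in W_i}\min\{0,v(x^w)\}\le\min_{w\in S_i}v(x^w)+\mu(x)\le v(f_i(x))+\mu(x).$$

*Condition (S3).* By (5),
$$S_i\subset O(1)\,Q_i^+\subset O(\kappa)\,Q_0^+\subset O(\kappa)\operatorname{conv}\Sigma.$$
Hence $\nu(f_i)$ and $\nu(g_i)$ are $O(\kappa)$.

Fix $\mathbf w$. For $\beta^l<k_j$, let $\pi_{jl}$ be the representative of $\beta^l\pi_j$ modulo $\sum_i\mathbb Zw_i$ that lies in $\sum_i[0,1)w_i$. It is a nonnegative vector, and $\nu(x^{\pi_{jl}})=O(\kappa)$. Every class modulo this lattice has a unique representative
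$$\sum_{j,l}d_{jl}\,\pi_{jl},\tag{7}$$
where, for each $j$, the $d_{jl}$ are the digits in base $\beta$ of an integer in $[0,k_j)$.

In $A_{\mathbf w}$, the monomials with exponents (7) are known nonzero rational multiples of the basis monomials in $z$. So, with $\lesssim B$ operations, any element of $A_{\mathbf w}$ can be written as a short polynomial in the $x^{\pi_{jl}}$, of size at most $2^n|\det\mathbf w|$.

Let $E_{\mathbf w}$ be the product of all the factors of $g_1,\dots,g_n$ not selected in $\mathbf w$. It is a unit in $A_{\mathbf w}$ and vanishes in the other factors of $A$. For $a=(a_{\mathbf w})\in A$, let $\Phi_{\mathbf w}$ be the short polynomial representing $a_{\mathbf w}/E_{\mathbf w}$, and put
$$\iota(a)=\sum_{\mathbf w}E_{\mathbf w}\,\Phi_{\mathbf w}\big((x^{\pi_{jl}})_{j,l}\big).$$
This is a linear section with $\nu(\iota(a))\lesssim\kappa$. The required cost follows from Remark 3 and from Corollary 2 with $R=K[t]/(t^h)$.

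#### 4.3.3 Complexity

The $g_i$ are products of $O(1)$ binomials, and each monomial takes $O(\log B)$ multiplications. Thus (S4) holds with $\mathcal L=N$, and (4) costs $\lesssim NB$.

When all the polynomials are supported on one set $\mathcal A\cup\Delta$, we can take $\mathcal L=1$. Apply the construction leading to (7) to the vectors $\alpha_1,\dots,\alpha_n$ of Section 4.3.1. Their determinant has absolute value at most $D$. Each $\alpha\in\mathcal A\cup\Delta$ can be written as
$$\alpha=\sum_{j,l}d_{jl}\pi_{jl}+\sum_im_i\alpha_i,\qquad m_i\in\mathbb Z,$$
and (6) gives $|m_i|\le2^{n-1}+\sum d_{jl}=2^{O(\sqrt{\log B})}$.

A polynomial supported on $\mathcal A\cup\Delta$ is therefore a Laurent monomial times a short polynomial of size $\lesssim D$ in the $x^{\pi_{jl}}$ and $x^{\alpha_i}$. By Corollary 2, it can be evaluated at a point of $A_h^n$ with invertible coordinates using $\lesssim Bh$ operations. The same holds for the polynomials $x_j\,\partial f_i/\partial x_j$, which proves (S4) with $\mathcal L=1$.

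For (4), use gcd's to split $q$ into at most $2^n$ factors, according to which coordinates vanish. For each factor, discard the terms of $f_0$ that involve those coordinates and replace the coordinates by $1$. The same evaluation method then costs $\lesssim B$. Forming the linear combinations of Section 4.1 costs $O(m\,\#\mathcal A)$.

Together with Theorem 8 and the bound $B=O(D)$, this proves our main result.

**Theorem 10.** *Fix $n$ and $\varepsilon>0$. A probabilistic algorithm computes geometric resolutions of witness sets of $V_0(\mathbf f),\dots,V_{n-1}(\mathbf f)$ within the following number of operations in $K$.*

1. *If $f_1,\dots,f_m$ are supported on $\mathcal A$ and $D=n!\operatorname{vol}\operatorname{conv}(\mathcal A\cup\Delta)$, the cost is*
$$O(m\,\#\mathcal A+D^{1+\varepsilon}).$$
2. *If $f_1,\dots,f_n$ are supported on $\mathcal A_1,\dots,\mathcal A_n$ and $D=MV_n(\mathcal A_1\cup\Delta,\dots,\mathcal A_n\cup\Delta)$, the cost is*
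$$O(\kappa ND^{1+\varepsilon}),$$
*where $N=\sum_i\#(\mathcal A_i\cup\Delta)$ and $\kappa\le d$ is as defined above.*

**Remark 11.** In `IsolatedZeros`, the coefficients of $\ell$ and $\ell'$ must avoid $B^{O(1)}$ hyperplanes, and $\lambda$ must avoid a hypersurface of degree $B^{O(1)}$. By the Schwartz–Zippel lemma, random integers with $O(\log B)$ bits make the error probability smaller than any fixed positive number. The random choices of Section 4.1 are of the kind discussed in the final remark of [8]. All our bounds count field operations. They are not bounds on the bit complexity over $\mathbb Q$, where the output itself can have size quadratic in $D$.

## References

[1] S. Basu, R. Pollack, M.-F. Roy, *Algorithms in Real Algebraic Geometry*, 2nd ed., Springer, 2006.

[2] W. Baur, V. Strassen, The complexity of partial derivatives, *Theoret. Comput. Sci.* 22 (1983).

[3] D. N. Bernstein, The number of roots of a system of equations, *Funct. Anal. Appl.* 9 (1975).

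[4] A. Bostan, M. F. I. Chowdhury, J. van der Hoeven, É. Schost, Homotopy techniques for multiplication modulo triangular sets, *J. Symbolic Comput.* 46 (2011).

[5] J. Canny, Generalised characteristic polynomials, *J. Symbolic Comput.* 9 (1990).

[6] A. L. Chistov, D. Yu. Grigoriev, Subexponential-time solving systems of algebraic equations, LOMI preprints, 1983.

[7] M. Giusti, G. Lecerf, B. Salvy, A Gröbner free alternative for polynomial system solving, *J. Complexity* 17 (2001).

[8] M. I. Herrero, G. Jeronimo, J. Sabia, Affine solution sets of sparse polynomial systems, *J. Symbolic Comput.* 51 (2013); arXiv:1110.3038.

[9] M. I. Herrero, G. Jeronimo, J. Sabia, Sparse systems and algorithmic equidimensional decomposition, arXiv:2505.08097.

[10] J. van der Hoeven, G. Lecerf, On the complexity exponent of polynomial system solving, *Found. Comput. Math.* 21 (2021).

[11] K. S. Kedlaya, C. Umans, Fast polynomial factorization and modular composition, *SIAM J. Comput.* 40 (2011).

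[12] G. Lecerf, Computing the equidimensional decomposition of an algebraic closed set by means of lifting fibers, *J. Complexity* 19 (2003).

[13] B. Mazur, L. Roberts, Local Euler characteristics, *Invent. Math.* 9 (1970).

[14] G. Pogudin, Persistent components in Canny's generalized characteristic polynomial, arXiv:2401.01948.

[15] J. M. Rojas, Solving degenerate sparse polynomial systems faster, *J. Symbolic Comput.* 28 (1999).

[16] F. Rouillier, Solving zero-dimensional systems through the rational univariate representation, *Appl. Algebra Engrg. Comm. Comput.* 9 (1999).

[17] G. Scheja, U. Storch, Über Spurfunktionen bei vollständigen Durchschnitten, *J. Reine Angew. Math.* 278/279 (1975).

[18] V. Shoup, Fast construction of irreducible polynomials over finite fields, *J. Symbolic Comput.* 17 (1994).

[19] V. Neiger, B. Salvy, É. Schost, G. Villard, Faster modular composition using two relation matrices, ISSAC 2026; arXiv:2601.17422.

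[20] J. von zur Gathen, J. Gerhard, *Modern Computer Algebra*, 3rd ed., Cambridge University Press, 2013.
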